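# Fluid limits and long-lived flocks for particle models of swarming on compact homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ self-propelled agents whose attitudes lie in a compact homogeneous space. Each attitude is subject to noise and relaxes in a time $\varepsilon$ towards the mean attitude within a distance $R$. This covers the swarming rigid bodies of Degond and Frouvelle and the time-continuous Vicsek model, in every dimension $n\ge2$. We prove that the particle system itself converges to self-organized hydrodynamics, at any noise level and for as long as the fluid solution is smooth, when $\varepsilon$ and $R$ vanish as powers of $N$. The viscous limit holds on a large class of homogeneous spaces. The inviscid limit holds when $R/\varepsilon$ exceeds a constant, under a symmetry condition satisfied by rotation groups and spheres. Under the same conditions, a flock keeps its global order for exponentially long times. The main tool is a Lyapunov functional built from the generalized collision invariants and the sensing kernel.

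**Key words:** interacting particle system, hydrodynamic limit, body-attitude alignment, Vicsek model, generalized collision invariant, homogeneous space, metastability.

**AMS Subject classification:** 35Q70, 35Q84, 35Q92, 60K35, 82C22.

## 1 Introduction

This paper is about agents which move in a direction set by their attitude, and which align this attitude with those of their neighbors. For attitudes in $\mathrm{SO}_n$, Degond and Frouvelle [7] identified the fluid model which should describe them, the self-organized hydrodynamics for body attitude (SOHB). Their derivation assumes that the particles are described by a kinetic equation, and that the kinetic solutions converge smoothly in the fluid scaling. They also anticipate a similar theory for other compact groups and homogeneous spaces. Here we go directly from the particles to the fluid model, with neither assumption, and we do so on homogeneous spaces. We also prove that the particle system sustains a flock far beyond the fluid time scale.

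There are two obstacles. The first is that Gronwall-type mean-field estimates lose a factor $e^{C/\varepsilon}$ on the fluid time scale, and so require exponentially many particles. Avoiding this loss calls for a stability estimate which is uniform in $\varepsilon$. The second is that the usual source of such an estimate, the relative entropy, is unavailable, because alignment does not conserve momentum. After linearization, the natural quadratic form conserved by transport is not the one dissipated by alignment.

We construct a functional which interpolates between such forms, according to the ratio of the wavelength to $R$. Its dissipation controls the fluctuations of the mean attitude seen by each particle, and keeps this mean away from the set where it is undefined.

Alignment dynamics of this type go back to Vicsek et al. [21], and their ordered phase is the subject of the Toner–Tu theory [20]. Degond and Motsch [11] derived the fluid model formally and introduced the generalized collision invariants (GCI) for this purpose. Rigid bodies were treated in [8, 7], and viscous corrections were derived formally in [10, 9].

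Rigorous results have concerned one change of scale at a time.

- Mean-field limits at fixed $\varepsilon$ are proved in [2, 4], and in [12] for jump processes with a slowly shrinking radius, in the spirit of [19].
- The passage from the kinetic Vicsek equation to its fluid model is studied in [15], in a class of solutions whose current is prescribed, which makes the equation linear. See [14] for a Hilbert expansion of the three-dimensional kinetic body-attitude model.
- For kinetic models with non-normalized alignment, homogeneous states are known to be stable below the ordering threshold [3], and slightly above it on small tori [18].

Direct limits from particles are known for noiseless Cucker–Smale dynamics [6]. We know of no published derivation of self-organized hydrodynamics from particles.

Three ingredients of the proof are borrowed. Combining an accurate approximate solution with a stability estimate follows Caflisch [5]. One term of our functional is the usual cross term of hypocoercivity [16, 13]. Restarting the dynamics near a manifold of equilibria was used for mean-field rotators in [1].

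Section 2 presents the model, and Section 3 states the results. Section 4 constructs an approximate kinetic solution and Section 5 proves its linear stability. The fluid limit is completed in Section 6, and the persistence of flocks is proved in Section 7. Section 8 concludes.

## 2 Microscopic model and scaling

### 2.1 Preliminaries: the attitude space

Let a compact Lie group $G$ act orthogonally on a Euclidean space $V$. Attitudes belong to an orbit $\mathcal M=Go$, which is connected, has positive dimension and spans $V$. We always assume that **the only vectors fixed by the stabilizer $G_o$ are the multiples of $o$**. An agent with attitude $A$ has velocity $v(A)$, where $v:V\to\mathbb R^n$ is linear and onto, and $n\geq 2$.

We give $\mathcal M$ the induced metric and the normalized volume $dA$. We write $P_{T_A}$ for the orthogonal projection on the tangent space at $A$, and $\mathfrak t=T_o\mathcal M$. The point $\mathcal P(J)$ of $\mathcal M$ nearest to $J$ is a smooth, $0$-homogeneous function of $J$ on an open cone $\mathcal U\supset\mathcal M$, and
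$$d\mathcal P(c\Gamma)=c^{-1}P_{T_\Gamma},\qquad c>0,\ \Gamma\in\mathcal M. \tag{2.1}$$

The main examples are the following.

- *Rigid bodies.* Here $\mathcal M=\mathrm{SO}_n$, $o=\mathrm I$, $A\cdot B=\frac12\mathrm{Tr}(A^TB)$ and $v(A)=Ae_1$. The group $G$ consists of the maps $A\mapsto gAh^T$ with $g,h\in\mathrm O_n$ and $\det g=\det h$. The map $\mathcal P$ is the polar factor on $\{\det J>0\}$.
- *The Vicsek model.* Here $\mathcal M=\mathbb S^{n-1}$, $G=\mathrm O_n$ and $v(A)=A$.
- *Stiefel manifolds* of orthonormal $k$-frames, $k<n$, with $G=\mathrm O_n\times\mathrm O_k$.
- *Closed connected subgroups* $\mathcal M\subset\mathrm{SO}_n$ which act absolutely irreducibly, with $G=\mathcal M\times\mathcal M$.

The inviscid limit requires a further condition.

**(S)** The reflection $\iota$, equal to $-1$ on $\mathfrak t$ and to $1$ on $\mathfrak t^\perp$, preserves $\mathcal M$. Every $G_o$-equivariant bilinear map $\mathfrak t\times\mathfrak t\to\mathfrak t^\perp$ is symmetric.

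**Lemma 2.1.** *Condition (S) holds for $\mathrm{SO}_n$ and $\mathbb S^{n-1}$, for all $n\ge2$.*

**Proof.** For the sphere, $\iota\in \mathrm O_n$, and an equivariant map is a multiple of $(X\cdot Y)o$. For $\mathrm{SO}_n$, $\iota$ is the transposition and $G_o$ is $\mathrm O_n$ acting by conjugation. By the first fundamental theorem for $\mathrm O_n$ [22], invariant multilinear forms are combinations of complete contractions. For antisymmetric $X,Y$ and symmetric $S$, the nonzero contractions are, up to sign, $\mathrm{Tr}(XY)\mathrm{Tr}S$ and $\mathrm{Tr}(XYS)=\mathrm{Tr}(YXS)$. Both are symmetric in $(X,Y)$. ∎

### 2.2 The particle model

Positions lie in $\mathbb T^n=\mathbb R^n/\mathbb Z^n$. Fix a radial probability density $K_1\in C_c^\infty(\mathbb R^n)$, and let $K_R$ be the periodization of $R^{-n}K_1(\cdot/R)$. We denote by $K$ the convolution with $K_R$ in $x$.

For a measure $f$ on $\mathbb T^n\times\mathcal M$, put $\rho_f=\int f\,dA$ and $J_f=\int Af\,dA$. Given $\kappa>0$, the particles solve
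$$dX_i=v(A_i)\,dt,\qquad dA_i=\frac\kappa\varepsilon P_{T_{A_i}}\mathcal P\big(KJ_{\mu_t}(X_i)\big)\,dt+\sqrt{\frac2\varepsilon}\,P_{T_{A_i}}\circ dW^i. \tag{2.2}$$
Here $\mu_t=\frac1N\sum_i\delta_{(X_i,A_i)}$, and the $W^i$ are independent Brownian motions in $V$. The solution exists as long as the vectors $KJ_{\mu_t}(X_i)$ stay in $\mathcal U$. For $\mathrm{SO}_n$, this is the model of [7] in macroscopic units.

The associated kinetic equation is $\mathcal N(f)=0$, where
$$\mathcal N(f)=\partial_tf+v(A)\cdot\nabla_xf-\frac1\varepsilon\Big[\Delta_Af-\kappa\nabla_A\cdot\big(fP_{T_A}\mathcal P(KJ_f)\big)\Big].$$

### 2.3 Scaling

We fix $\nu\ge0$ and $\delta\in(0,1)$, and assume
$$|R^2/\varepsilon-\nu|\le\varepsilon^\delta,\qquad R\ge\lambda_0\varepsilon. \tag{2.3}$$
The constant $\lambda_0\ge1$ is fixed in Lemma 5.2. It depends only on $\mathcal M$, $v$, $\kappa$ and $K_1$. If $\nu>0$, the second condition is automatic for small $\varepsilon$. We set
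$$\eta=\varepsilon+|R^2/\varepsilon-\nu|,\qquad k_2=\frac1{2n}\int|z|^2K_1(z)\,dz .$$

## 3 Hydrodynamic limit (I): main results and first steps of the proof

### 3.1 Statement of the results

Let $M_\Gamma(A)=Z^{-1}e^{\kappa\Gamma\cdot A}$ be the von Mises probability density. Its mean is $c_1\Gamma$ with $c_1>0$ (Lemma 3.3). For $X\in T_\Gamma\mathcal M$, the GCI $\psi^\Gamma_X$ is defined by
$$-\nabla_A\cdot(M_\Gamma\nabla_A\psi_X^\Gamma)=(X\cdot A)M_\Gamma,\qquad \int\psi_X^\Gamma M_\Gamma\,dA=0.$$
The fluid model for a density $\rho>0$ and a mean attitude $\Gamma\in\mathcal M$ is
$$\begin{aligned}&\partial_t\rho+c_1\nabla_x\cdot(\rho\, v(\Gamma))=0,\\ &\int\psi_X^\Gamma\,(\partial_t+v(A)\cdot\nabla_x)(\rho M_\Gamma)\,dA=\nu k_2c_1\,X\cdot\Delta_x(\rho\Gamma),\qquad\forall X\in T_\Gamma\mathcal M.\end{aligned} \tag{3.1}$$

For $\mathrm{SO}_n$ with $n\ge3$, the integral is evaluated in [7, Section 7]. With $\Omega_1=\Gamma e_1$ and the constants $c_2,c_4$ of that paper, the second equation becomes
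$$\rho(\partial_t+c_2\Omega_1\cdot\nabla_x)\Gamma=-\Big[\tfrac1\kappa\nabla_x\rho\wedge\Omega_1+c_4\rho\big((\Gamma(\nabla_x\cdot\Gamma))\wedge\Omega_1+\nabla_x\wedge\Omega_1\big)\Big]\Gamma+\nu k_2\gamma\,P_{T_\Gamma}\Delta_x(\rho\Gamma),$$
where $\gamma>0$ is defined in Section 3.2. For $\nu=0$, this is the SOHB system. On the sphere, (3.1) is the system of [11, 10].

A *frame* for $\Gamma$ is a smooth $G$-valued map $U$ with $Uo=\Gamma$. Frames always exist in the group examples. In general, one exists on $[0,T]\times\mathbb T^n$ as soon as one exists at $t=0$, for instance when $\Gamma(0,\cdot)$ is homotopic to a constant.

**Theorem 3.1 (fluid limit).** *Let $\kappa>0$. Assume that $\nu>0$, or that $\nu=0$ and (S) holds. Let $(\rho,\Gamma)$ be a smooth solution of (3.1) on $[0,T]\times\mathbb T^n$ which has a frame, with $\rho>0$ and $\int\rho\,dx=1$. There are $C,m,\varepsilon_0>0$ with the following property.*

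*Suppose that $\varepsilon\le\varepsilon_0$, that (2.3) holds, and that*
$$N\ge\varepsilon^{-1-\delta}R^{-2n}. \tag{3.2}$$
*Let the particles be initially independent, with density $\rho M_\Gamma|_{t=0}$. Then, with probability at least $1-\exp(-\varepsilon^{-\delta/4})$, System (2.2) is defined on $[0,T]$, and for all $t\le T$,*
$$\|K\rho_{\mu_t}-\rho\|_{L^\infty}+\|KJ_{\mu_t}-c_1\rho\Gamma\|_{L^\infty}+\|\mu_t-\rho M_\Gamma\|_{H^{-m}}\le C\eta .$$

The second result concerns much longer times.

**Theorem 3.2 (persistence of flocks).** *Assume (S), and let $\kappa>0$. Let $\varepsilon$ be small enough, $\lambda_0\varepsilon\le R\le\sqrt\varepsilon$ and $N_*:=N\varepsilon^7R^{4n}\ge1$. Let the particles be initially independent, with uniform positions and with attitudes of law $M_{\Gamma_0}$ for some $\Gamma_0\in\mathcal M$.*

*Then, with probability at least $1-e^{-N_*}$, System (2.2) is defined up to time $e^{N_*}$, and for every $t\le e^{N_*}$ there is $\Gamma_t\in\mathcal M$ such that*
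$$\|K\rho_{\mu_t}-1\|_{L^\infty}+\|KJ_{\mu_t}-c_1\Gamma_t\|_{L^\infty}\le\varepsilon .$$
*In particular, for rigid bodies and for the Vicsek model, the order parameter $|\frac1N\sum_iv(A_i)|$ equals $c_1+O(\varepsilon)$ throughout this time.*

**Remark 3.1.** (i) No smallness is required of the fluid solution, of $T$ or of $\kappa$, and no stability hypothesis is made.

(ii) The scaling of [7] has $R$ proportional to $\varepsilon$. In that case the error is $O(\varepsilon)$, and $N\ge\varepsilon^{-2n-1-\delta}$ suffices. The proportionality constant does not affect the limit, but our proof needs it to be at least $\lambda_0$.

(iii) The exponents in (3.2) and in $N_*$ are not claimed to be optimal.

From now on $\varepsilon$ is small, and $\varepsilon\le R\lesssim\sqrt\varepsilon$. Constants in $\lesssim$ do not depend on $\varepsilon,R,N$. For smooth fields, $f=O(\eta)$ means that each derivative of $f$ in position and attitude is bounded by $C\eta$, uniformly in time.

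### 3.2 Equilibria and generalized collision invariants

Write $M=M_o$ and $\langle\varphi\rangle=\int\varphi(B)M(B)\,dB$. The operator
$$\mathcal A\varphi=-M^{-1}\nabla\cdot(M\nabla\varphi)$$
is self-adjoint in $L^2(M)$. Its kernel consists of the constants, and it has a spectral gap. Let $B_j$ be the coordinates of $B$ in an orthonormal basis $(\mathbf e_j)$ of $V$.

**Lemma 3.3.** *There is $c_1>0$ such that $\langle B\rangle=c_1o$ and $\kappa\langle(X\cdot B)B\rangle=c_1X$ for $X\in\mathfrak t$. The covariance matrix of $(B_j)$ is positive definite.*

**Proof.** The vector $\langle B\rangle$ is fixed by $G_o$, so it equals $c_1o$. Hence $\int AM_\Gamma\,dA=c_1\Gamma$ for all $\Gamma$. Differentiating in $\Gamma$ gives the second identity, which shows that $c_1>0$.

The barycenter of $\mathcal M$ is a multiple of $o$ fixed by $G$, so it is $0$. A linear form which is constant on $\mathcal M$ therefore vanishes on $\mathcal M$, hence on $V$. ∎

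Put $\mathfrak a=\{X\cdot B:X\in\mathfrak t\}$ and $\mathfrak k=\mathbb R\oplus\mathfrak a$. Let $\Pi$ be the orthogonal projection of $L^2(M)$ on $\mathfrak a$. The operator $\gamma=(\Pi\mathcal A^{-1}|_{\mathfrak a})^{-1}$ is symmetric and positive definite. It is scalar for $\mathrm{SO}_n$, by invariance under $\mathrm O_n$.

Define $\Psi:\mathfrak k\to L^2(M)$ by $\Psi1=1$ and $\Psi=\mathcal A^{-1}\gamma$ on $\mathfrak a$. Its range is spanned by the constants and the GCI, and
$$\Pi\Psi=\mathrm{Id}\ \text{ on }\mathfrak a,\qquad\mathcal A\Psi\mathfrak k\subset\mathfrak a. \tag{3.3}$$
So the adjoint $\Pi_0=\Psi^*$ is a projection onto $\mathfrak k$, and $\Pi_0\mathcal A(1-\Pi)=0$.

Under (S), functions are called even or odd with respect to $\iota$, and $\mathcal A$ preserves parity. We use two consequences of (S).

- **(S1)** The odd part of each $B_j$ belongs to $\mathfrak a$.
- **(S2)** If $\Psi_1,\Psi_2\in\{\mathrm{Id},\Psi\}$, the form $(b,b')\mapsto\langle B_j\,\Psi_1b\,\Psi_2b'\rangle$ is symmetric on $\mathfrak a$.

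For (S2), note that $\Psi_1b\,\Psi_2b'$ is even. Its moment against $B$ is thus an equivariant bilinear map with values in $\mathfrak t^\perp$.

### 3.3 Structure of the fluid model

Given a frame $U$, we use the relative attitude $B=U^{-1}A$ and the vector fields $\omega_j=v(U\mathbf e_j)$, so that $v(A)=\sum_j B_j\omega_j$. Put $\Gamma=Uo$, $\partial_0=\partial_t$, $\partial_j=\omega_j\cdot\nabla_x$, and
$$\mathcal E(\rho,U)=q_0+\sum_{j\ge1}B_jq_j-\kappa\nu k_2\,\mathcal A(Y_\Delta\cdot B),$$
where
$$q_j=\partial_j\rho+\kappa\rho\,(U^{-1}\partial_j\Gamma)\cdot B\in\mathfrak k,\qquad Y_\Delta=P_{\mathfrak t}U^{-1}\Delta_x(\rho\Gamma).$$
The first two terms of $\mathcal E$ equal $M_\Gamma^{-1}(\partial_t+v\cdot\nabla_x)(\rho M_\Gamma)$. Hence (3.1) is the equation $\Pi_0\mathcal E(\rho,U)=0$.

**Lemma 3.4.** *Let $(\rho,U)$ be as in Theorem 3.1, and let $s=O(\eta)$ be a smooth $\mathfrak k$-valued source. The equation $\Pi_0\mathcal E(\rho',U')=s$ has a smooth solution on $[0,T]$ with the same initial data as $(\rho,U)$, equal to $(\rho,U)$ if $s=0$. If two such sources differ by $O(\eta^k)$, so do the solutions and their first time derivatives.*

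**Proof.** Seek $U'=U\exp y$, with $y$ small in a fixed complement of $\mathrm{Lie}(G_o)$ in $\mathrm{Lie}(G)$. Up to terms of order zero, $q_j=\mathcal I\partial_j(\rho',y)$, where $\mathcal I(t,x,\rho',y)$ is an isomorphism onto $\mathfrak k$.

Suppose $\nu=0$. The operators $q\mapsto\Pi_0(B_jq)$ are symmetric on $\mathfrak k$. This follows from (S2) and from the identity $\langle B_j\Psi b\rangle=\langle B_jb\rangle$ for $b\in\mathfrak a$, which is a consequence of (S1) and (3.3). After multiplication by $\mathcal I^T$, the system is symmetric hyperbolic.

Suppose $\nu>0$. We have $\Pi_0\mathcal A=\gamma$ on $\mathfrak a$, and $Y_\Delta$ contains no second derivative of $\rho'$, since $P_{\mathfrak t}o=0$. The system therefore couples a scalar transport equation for $\rho'$ to a symmetrizable, strongly parabolic system for $y$. It is symmetric hyperbolic–parabolic in the sense of [16].

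In both cases we apply the classical $H^q$ theory [17, 16]. Smooth solutions exist locally in time. A smooth solution on $[0,T]$ persists under sources which are small in a fixed Sobolev norm of high enough order, and higher regularity propagates. The linear equation for the difference of two solutions bounds this difference in each $H^q$ by that of the sources. Time derivatives are then read off the equations. ∎

In particular, every smooth framed initial datum with $\rho>0$ and unit mass generates a solution to which Theorem 3.1 applies.

## 4 An approximate solution of the kinetic equation

**Proposition 4.1.** *In the setting of Theorem 3.1, for every $q$ there is a smooth positive function*
$$F(t,x,A)=\big(\rho^\varepsilon+\varepsilon h(t,x,B)\big)M(B),\qquad B=(U^\varepsilon)^{-1}A,$$
*such that $F=\rho M_\Gamma$ at $t=0$ and $\mathcal N(F)=O(\varepsilon^q)$. Moreover, $(\rho^\varepsilon,U^\varepsilon)=(\rho,U)+O(\eta)$, and $h$ and $\partial_tU^\varepsilon$ are $O(1)$.*

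**Proof.** Consider any $F$ of this form, built from fields $(\rho',U',h)=O(1)$ with $\partial_tU'=O(1)$ and $\rho'$ bounded below. Write $\Pi h=Y_h\cdot B$ with $Y_h\in\mathfrak t$.

We have $J_F=U'(c_1\rho'o+\varepsilon\langle hB\rangle)$, and $P_{\mathfrak t}\langle hB\rangle=c_1Y_h/\kappa$ by Lemma 3.3. On smooth functions, $K=1+R^2k_2\Delta_x+O(R^4)$. So (2.1) gives
$$U'^{-1}\mathcal P(KJ_F)=o+\frac{\varepsilon Y_h}{\kappa\rho'}+\frac{R^2k_2Y_\Delta}{\rho'}+O(\varepsilon^2).$$
Since $-\nabla\cdot(MP_{T_B}Y)=M\mathcal A(Y\cdot B)$, we obtain
$$\mathcal N(F)=M\Big[\mathcal E(\rho',U')+\varepsilon\partial_th+\mathcal A(1-\Pi)h-\eta\,\mathcal G(\rho',U',\partial_tU',h)\Big]. \tag{4.1}$$
The remainder $\mathcal G$ collects the Taylor remainders above, the term proportional to $R^2/\varepsilon-\nu$, and the transport of $\varepsilon hM$ other than $\varepsilon M\partial_th$. It is built from smooth functions, moments, derivatives in $(x,B)$, and the operators $K$, $(K-1)/R^2$ and $(K-1-R^2k_2\Delta_x)/R^4$, with bounded coefficients. Hence $\mathcal G=O(1)$, and $\mathcal G$ changes by $O(\eta^k)$ when its arguments do.

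The operator $\mathcal A(1-\Pi)$ maps $\ker\Pi_0$ to itself. The isomorphism $1-\Pi:\ker\Pi_0\to\mathfrak k^\perp$ conjugates it to $(1-\Pi)\mathcal A|_{\mathfrak k^\perp}$. The latter is self-adjoint and positive definite, and differs from $\mathcal A$ by a smoothing operator of finite rank. So $e^{-t\mathcal A(1-\Pi)}$ decays exponentially on $\ker\Pi_0$, in every Sobolev norm.

Set $\mathcal G_0=0$. Given $\mathcal G_k=O(1)$, define $(\rho_k,U_k)$ by Lemma 3.4, and then $h_k$, through
$$\Pi_0\mathcal E(\rho_k,U_k)=\eta\Pi_0\mathcal G_k,$$
$$\varepsilon\partial_th_k+\mathcal A(1-\Pi)h_k=(1-\Pi_0)\big(\eta\mathcal G_k-\mathcal E(\rho_k,U_k)\big),\qquad h_k(0)=0 .$$
By Duhamel's formula, $h_k=O(1)$. Put $\mathcal G_{k+1}=\mathcal G(\rho_k,U_k,\partial_tU_k,h_k)$.

Lemma 3.4 and Duhamel's formula give $\mathcal G_{k+1}-\mathcal G_k=O(\eta^k)$ by induction. By (4.1), the $k$-th iterate has residual $\eta M(\mathcal G_k-\mathcal G_{k+1})=O(\eta^{k+1})$. As $\eta\le2\varepsilon^\delta$, a finite $k$ suffices. ∎

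## 5 Stability of the linearized dynamics

We treat two settings together.

- **(H)** $F$ is given by Proposition 4.1 with $q=3n+4$, and $t\le T$. We now write $(\rho,U)$ for $(\rho^\varepsilon,U^\varepsilon)$.
- **(F)** Condition (S) holds, $F=M_\Gamma$ with $\Gamma=Uo$ constant, $\rho=1$ and $t<\infty$. Here $\mathcal N(F)=0$, and all constants will be independent of $t$ and $\Gamma$.

### 5.1 The backward equation

Put $\bar J=KJ_F$. The adjoint of the kinetic generator linearized at $F$ is
$$\mathcal L_t\Phi=v\cdot\nabla_x\Phi+\frac1\varepsilon\big(\Delta_A\Phi+\kappa\mathcal P(\bar J)\cdot\nabla_A\Phi\big)+\frac\kappa\varepsilon A\cdot K\Big[d\mathcal P(\bar J)^T\!\int F\nabla_A\Phi\,dA\Big].$$
Given a time $t$ and a smooth function $\Theta(x,A)$, let $\Phi=\Phi^{t,\Theta}$ solve
$$\partial_s\Phi+\mathcal L_s\Phi=0\quad(0\le s\le t),\qquad\Phi(t)=\Theta. \tag{5.1}$$
This is a backward Kolmogorov equation with smooth coefficients, perturbed by a smoothing operator. It therefore has a unique smooth solution.

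Let $\Lambda=(1-R^2\Delta_x-\Delta_A)^{1/2}$, and let $\|\cdot\|$ denote the $L^2$ norm. The rest of this section proves the following estimates.

**Proposition 5.1.** *In both settings, for every integer $q\ge0$,*
$$\sup_{s\le t}\|\Lambda^q\Phi(s)\|\lesssim\|\Lambda^q\Theta\|. \tag{5.2}$$
*In setting (H),*
$$\int_0^t\|\nabla_A\Phi\|^2ds\lesssim\varepsilon\big(\|\Theta\|^2+R^{-2}\|\Theta\|^2_{H_x^{-1}H^1_A}\big). \tag{5.3}$$
*In setting (F), let $\theta(B)=\int\Theta(x,UB)\,dx$ and $\Phi_\infty(UB)=\langle\theta\rangle+(\Psi\Pi\theta)(B)$. Then*
$$\|\Phi(0)-\Phi_\infty\|\lesssim e^{-c\varepsilon t}\|\Theta\|. \tag{5.4}$$

We first record some facts about $K$. Its symbol is $k(R\xi)$, where $k=\widehat{K_1}$ is real and Schwartz. It satisfies $|k|\le1$, $1-k(\zeta)\gtrsim\min(1,|\zeta|^2)$ and $|\nabla k|^2\lesssim1-k$. With $\tilde K=(1-R^2\Delta_x)^{-1/2}$, it follows that
$$\|\nabla_xKf\|\lesssim\|\nabla_x\tilde Kf\|\lesssim R^{-1}\|(1-K)^{1/2}f\|. \tag{5.5}$$
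The symbols of $K$ and $\tilde K$ are bounded in $S^0$ uniformly in $R$. Their commutators with a smooth vector field are thus bounded on $L^2$ uniformly in $R$.

Now set $\tau=t-s$ and $\varphi(\tau,x,B)=\Phi(s,x,UB)$. For functions of $(x,B)$, the norm $\|\cdot\|$ and the inner product $(\cdot,\cdot)$ refer to $dx\,M\,dB$, and $\nabla=\nabla_B$. Introduce the skew-adjoint operators
$$D_j=\omega_j\cdot\nabla_x+\tfrac12\nabla_x\cdot\omega_j,\qquad\mathcal T=\sum_jB_jD_j .$$

Write $\Pi\mathcal A\varphi=Y\cdot B$ with $Y\in\mathfrak t$. For $X\in\mathfrak t$ we have $X\cdot\langle\nabla\varphi\rangle=\langle(X\cdot B)\mathcal A\varphi\rangle$, so Lemma 3.3 gives $Y=(\kappa/c_1)P_{\mathfrak t}\langle\nabla\varphi\rangle$. Moreover, $\bar J=c_1\rho\,Uo+O(\varepsilon)$. By (2.1), the last term of $\mathcal L$ is therefore $\varepsilon^{-1}B\cdot U^{-1}K(UY)$, up to an operator of size $O(1)$. Equation (5.1) becomes
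$$\partial_\tau\varphi=\mathcal T\varphi-\frac1\varepsilon(1-K\Pi)\mathcal A\varphi+S, \tag{5.6}$$
with
$$S=\mathcal Z\varphi+\frac1\varepsilon B\cdot\big(U^{-1}K(UY)-KY\big). \tag{5.7}$$
Here $\mathcal Z$ comes from the derivatives of $U$ and from the $O(\varepsilon)$ corrections. It is the sum of a first-order differential operator in $B$ with $O(1)$ coefficients, and of a term $B\cdot U^{-1}K\langle\beta\varphi\rangle$ with a $V$-valued kernel $\beta=O(1)$. In setting (F), $S=0$.

### 5.2 The Lyapunov functional

We distinguish two cases.

- **Case I:** (S) holds. Let $\mathsf O$ be the projection on odd functions.
- **Case II:** (S) fails, so that $\nu>0$ and $R^{-1}\lesssim\varepsilon^{-1/2}$. Let $\mathsf O\varphi=\varphi-\langle\varphi\rangle$.

In both cases, $\mathsf O$ is an orthogonal projection which commutes with $\mathcal A$ and whose range contains $\mathfrak a$. Put $\Pi'=\mathsf O-\Pi$ and $Q=\mathsf O-\Psi\Pi$. We decompose
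$$\varphi=u+e+\Psi b+g,\qquad u=\langle\varphi\rangle,\quad e=(1-\mathsf O)\varphi-u,\quad b=\Pi\varphi,\quad g=Q\varphi .$$
Then $\Pi'g=g$, and $p:=\Pi'\varphi$ equals $(\Psi-1)b+g$. The dissipated quantities will be
$$d_1^2=\|\nabla e\|^2+\|(1-K)^{1/2}\nabla\mathsf O\varphi\|^2,\qquad d_2=\|\nabla Kg\|,\qquad d_3=\|\nabla_x\tilde Ku\| .$$
Poincaré's inequality on $\mathcal M$ and the splitting $g=Kg+(1-K)g$ give
$$\|(1-K)^{1/2}(\varphi-u)\|\lesssim\|(1-K)^{1/2}\nabla\varphi\|\lesssim d_1,\qquad \|e\|+\|g\|\lesssim d_1+d_2,\qquad\|\nabla\varphi\|\lesssim d_1+d_2+\|\varphi\| . \tag{5.8}$$

**Lemma 5.2.** *There is $\lambda_0=\lambda_0(\mathcal M,v,\kappa,K_1)$ with the following property. For $R\ge\lambda_0\varepsilon$ and $\varepsilon$ small, there is a quadratic form $\mathcal H$, uniformly equivalent to $\|\varphi\|^2$, such that every smooth solution of (5.6), with an arbitrary source $S$, satisfies*
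$$\frac{d\mathcal H}{d\tau}+c\Big(\frac{d_1^2+d_2^2}\varepsilon+\varepsilon d_3^2\Big)\le C\mathcal R,\qquad\mathcal R=\|\varphi\|\big(\|\varphi\|+\|S\|+\varepsilon^{-1/2}d_1\big).$$
*In setting (F) with $S=0$, the right-hand side can be replaced by $0$.*

**Proof.** Constants $C_0\geq1$ depend only on $\mathcal M,v,\kappa,K_1$. Constants $C$ may also depend on $\nu$ and on derivatives of $U$. In Case I, every term bounded by $C\mathcal R$ below contains $S$ or a derivative of $U$, which will prove the last assertion.

By (5.5) and (5.8), for $K'\in\{K,\tilde K\}$,
$$\|K'\mathcal T\varphi-\mathcal TK'u\|\le C_0d_1/R+C\|\varphi\|. \tag{5.9}$$
Also, if $f$ is the image of $\varphi-u$ by a fixed bounded operator acting in $B$, then
$$\|D_jK'f\|+\|K'D_jf\|\le C_0d_1/R+C\|\varphi\|. \tag{5.10}$$

*Step 1: the main energy.* Let
$$E_1=\|\varphi\|^2-(Kp,p)=\|u\|^2+\|e\|^2+\|b\|^2+\|(1-K)^{1/2}p\|^2 .$$
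Since $\Pi'\Pi=0$, we have the key identity
$$(1-K\Pi')(1-K\Pi)=1-K\mathsf O .$$
Moreover, $((1-K\mathsf O)\varphi,\mathcal A\varphi)=d_1^2$ and $\mathcal T$ is skew-adjoint. Therefore
$$\tfrac12E_1'\le-d_1^2/\varepsilon-(Kp,\mathcal T\varphi)+C\mathcal R.$$

In Case II, (5.10) gives $|(Kp,\mathcal T\varphi)|=|(\mathcal TKp,\varphi)|\le C\mathcal R$.

In Case I, $\Pi'B_j=0$ by (S1), so $(Kp,\mathcal Tu)=0$. What remains is
$$(Kp,\mathcal T\varphi)=-(\mathcal TKp,e+g)+(g,K\mathcal T\Psi b)+(K(\Psi-1)b,\mathcal T\Psi b).$$
By (5.8) and (5.10), the first two terms are bounded by $C_0d_1(d_1+d_2)/R+C\|\varphi\|^2$. The third is $\sum_j(Kb,\mathsf S_jD_jb)$, where the constant matrices $\mathsf S_j$ are symmetric by (S2). It thus equals $\frac12\sum_j(b,\mathsf S_j[K,D_j]b)$, and is bounded by $C\|\varphi\|^2$.

In both cases,
$$E_1'\le-2d_1^2/\varepsilon+C_0(d_1^2+d_2^2)/R+C\mathcal R. \tag{5.11}$$

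*Step 2: long waves of $g$.* Let $E_2=\|Kg\|^2$. We have $Q(1-\Pi)=\Pi'$, and $\Pi'\mathcal A\varphi=\Pi'\mathcal Ag$ by (3.3). This is where the GCI are used. Applying $Q$ to (5.6) gives
$$\partial_\tau g=-\frac1\varepsilon\Pi'\mathcal Ag-\frac1\varepsilon(1-K)Q\Pi\mathcal A\varphi+Q(\mathcal T\varphi+S).$$
The operator $\Pi\mathcal A$ is bounded and annihilates constants, so $\|(1-K)Q\Pi\mathcal A\varphi\|\le C_0d_1$. We take the inner product with $K^2g$, and use (5.9), $R\ge\varepsilon$ and $\|Kg\|\le C_0d_2$. This gives
$$\tfrac12E_2'\le-d_2^2/\varepsilon+C_0d_2(d_1/\varepsilon+d_3)+C\mathcal R,$$
whence
$$E_2'\le-d_2^2/\varepsilon+C_0d_1^2/\varepsilon+C_0\varepsilon d_3^2+C\mathcal R. \tag{5.12}$$
Since $g=Kg+(1-K)p-(1-K)(\Psi-1)b$, the sum $E_1+E_2$ is equivalent to $\|\varphi\|^2$, with constants of type $C_0$.

In Case II, $\varepsilon d_3^2\le\varepsilon R^{-2}\|\varphi\|^2\le C\mathcal R$. The form $\mathcal H=C_0E_1+E_2$ then has the required properties, as $\varepsilon/R\to0$. From now on we are in Case I.

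*Step 3: the component $u$.* Let $m_j=\langle(B_j-\langle B_j\rangle)\varphi\rangle$ and
$$E_3=-\varepsilon\sum_j(\tilde Km_j,D_j\tilde Ku),\qquad\text{so that}\quad|E_3|\le(C_0\varepsilon/R+C\varepsilon)\|\varphi\|^2 .$$
The even part of $B_j$ pairs with $(1-K\Pi)\mathcal A\varphi$ only through $e$. Its odd part lies in $\mathfrak a$, and so produces a factor $1-K$. The contribution of this term to $\partial_\tau m_j$ thus has norm at most $C_0d_1/\varepsilon$.

Let $(C_{jl})$ be the covariance matrix of Lemma 3.3. By (5.9),
$$\Big\|\tilde K\partial_\tau m_j-\sum_lC_{jl}D_l\tilde Ku\Big\|\le C_0d_1/\varepsilon+C(\|\varphi\|+\|S\|),$$
$$\|\tilde K\partial_\tau u\|\le C_0(d_3+d_1/R)+C(\|\varphi\|+\|S\|).$$
Now
$$E_3'=-\varepsilon\sum_j\Big[(\tilde K\partial_\tau m_j,D_j\tilde Ku)-(D_j\tilde Km_j,\tilde K\partial_\tau u)+(\tilde Km_j,(\partial_\tau D_j)\tilde Ku)\Big].$$
The matrix $(C_{jl})$ is positive definite, and $\sum_j|\omega_j\cdot\xi|^2=|v^T\xi|^2\ge|\xi|^2/C_0$. The operators $\varepsilon D_j\tilde K$ and $\varepsilon(\partial_\tau D_j)\tilde K$ are uniformly bounded. With (5.10), we find
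$$E_3'\le-\varepsilon d_3^2/C_0+C_0(d_1d_3+d_1^2/\varepsilon)+C\mathcal R.$$
By Young's inequality, after enlarging $C_0$,
$$E_3'\le-\varepsilon d_3^2/C_0+C_0d_1^2/\varepsilon+C\mathcal R. \tag{5.13}$$

*Step 4: combination.* Take the same $C_0$ in (5.11)–(5.13). Put $\alpha_3=2C_0^2$, $\alpha_1=C_0(1+\alpha_3)$ and $\mathcal H=\alpha_1E_1+E_2+\alpha_3E_3$. Then
$$\mathcal H'\le-\Big(\frac1\varepsilon-\frac{\alpha_1C_0}R\Big)(d_1^2+d_2^2)-\varepsilon d_3^2+C\mathcal R .$$
It remains to choose $\lambda_0\ge2\alpha_1C_0$, large enough that $\alpha_3|E_3|\le\frac12(E_1+E_2)$ for small $\varepsilon$. ∎

### 5.3 Proof of Proposition 5.1

*Sobolev estimates in $x$.* For $r\in\mathbb Z$, let $\varphi_r=(1-\Delta_x)^{r/2}\varphi$ and $\|\varphi\|_r=\|\varphi_r\|$. We first estimate the source (5.7). We have
$$U^{-1}K(UY)-KY=\int K_R(z)\big[U(x)^{-1}U(x-z)-1\big]Y(x-z)\,dz .$$
Expand the bracket to first order in $z$. The linear term involves the multiplier $R\nabla k(R\xi)$, which is bounded by $CR(1-k(R\xi))^{1/2}$. So the $H^r$ norm of this expression is at most $CR\|(1-K)^{1/2}Y\|_r+CR^2\|Y\|_r$. With (5.8) and $R^2\lesssim\varepsilon$, we obtain
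$$\|S\|_r\lesssim\|\varphi\|_r+\varepsilon^{-1/2}(d_1+d_2)(\varphi_r).$$

The function $\varphi_r$ solves (5.6) with source $(1-\Delta_x)^{r/2}S+[(1-\Delta_x)^{r/2},\mathcal T]\varphi$, and the commutator term has norm at most $C\|\varphi\|_r$. Lemma 5.2, Young's inequality and Gronwall's lemma give
$$\sup_\tau\|\varphi\|_r^2+\frac1\varepsilon\int_0^t(d_1^2+d_2^2)(\varphi_r)\,d\tau\lesssim\|\varphi(0)\|_r^2 . \tag{5.14}$$
In setting (F) there is neither source nor commutator, so the constant does not depend on $t$.

*Proof of (5.2).* The change of variables $A=UB$ preserves the norms $\|\Lambda^q\cdot\|$ up to constants. By (5.14) with $r=0$ and $r=q$,
$$X_q:=\sup_\tau\|(1-R^2\Delta_x)^{q/2}\varphi\|\lesssim\|\Lambda^q\Theta\|.$$
For $q\ge1$, write (5.6) as $\varepsilon\partial_\tau\varphi+(1+\mathcal A)\varphi=f$. Since $\varepsilon\le R$, we have $\|(1+\mathcal A)^{(q-1)/2}f\|\lesssim\|\Lambda^q\varphi\|$. So $y_q=\|(1+\mathcal A)^{q/2}\varphi\|^2$ satisfies
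$$\varepsilon y_q'+y_{q+1}\le C\|\Lambda^q\varphi\|^2\le C(y_q+X_q^2).$$
Interpolating $y_q$ between $y_0$ and $y_{q+1}$ gives $\varepsilon y_q'+y_q\le CX_q^2$. This proves (5.2).

*Proof of (5.3).* For $\xi\in2\pi\mathbb Z^n\setminus\{0\}$,
$$1\lesssim(1-k(R\xi))\big(1+R^{-2}(1+|\xi|^2)^{-1}\big).$$
For these modes, use the first estimate of (5.8) and (5.14) with $r=0$ and $r=-1$. For $\xi=0$, use the last estimate of (5.8), (5.14) with $r=-1$, and $1\lesssim\varepsilon R^{-2}$. We get
$$\int_0^t\|\nabla\varphi\|^2d\tau\lesssim\varepsilon\big(\|\varphi(0)\|^2+R^{-2}\|\varphi(0)\|_{-1}^2\big).$$
Finally, $\|\varphi(0)\|_{-1}\lesssim\|\Theta\|_{H^{-1}_xH^1_A}$. To see this, write $\Theta=\Theta_0+\sum_l\partial_{x_l}\Theta_l$ with $\Theta_l\in L^2_xH^1_A$, and apply the chain rule to $\Theta_l(x,UB)$.

*Proof of (5.4).* In setting (F), the Fourier modes in $x$ decouple. On nonzero modes, $1-K\gtrsim R^2\geq\varepsilon^2$ and $d_3\gtrsim\|u\|$. Lemma 5.2 and (5.8) then give $\mathcal H'\le-c\varepsilon\mathcal H$.

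On the zero mode, $\varepsilon\partial_\tau\varphi=-(1-\Pi)\mathcal A\varphi$. So $u$ and $b$ are constant, and $e+g\in\mathfrak k^\perp$ decays at rate $c/\varepsilon$. ∎

## 6 Hydrodynamic limit (II): final steps of the proof

### 6.1 A seminorm adapted to the sensing radius

Put $\bar n=n+\dim\mathcal M$ and $a=\delta/(12\bar n+32)$, with $\delta=1/2$ in setting (F). Fix an integer $m\ge2\bar n+2$ such that $a(m-1-\bar n)\ge3n+3$. For dyadic $\ell\ge1$, let $\mathsf P_\ell$ be the spectral projection of $\Lambda$ on $[\ell,2\ell)$.

Let $\mathcal F$ be the following family of test functions, each of which has a level $\ell$.

1. The functions $(R\partial_x)^\alpha K_R(x_0-x)\chi(A)$, where $x_0\in\mathbb T^n$, $|\alpha|\le m$, and $\chi$ is $1$ or a coordinate of $A$. Their level is $\ell=1$.
2. The functions $\ell^{-\bar n}\mathsf P_\ell\delta_y$, where $y\in\mathbb T^n\times\mathcal M$ and $\ell\le\varepsilon^{-a}$.

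We set
$$[w]=\sup_{\Theta\in\mathcal F}\ell^{\bar n+1-m}|w(\Theta)|,\qquad w(\Theta)=\int\Theta\,dw.$$
For smooth $w$, the Sobolev embedding gives $[w]\lesssim\|w\|_{H^{\bar n}}$. We also define
$$(T_*,\mathcal B)=(T,\ \varepsilon^{1-2a}R^{-n})\ \text{ in (H)},\qquad (T_*,\mathcal B)=(\varepsilon^{-1-a},\ \varepsilon^{-1-a}R^{-n})\ \text{ in (F)}.$$

**Lemma 6.1.** *Let $\Theta\in\mathcal F$ have level $\ell$, and let $t\le T_*$. For every integer $q\geq0$, $\Phi=\Phi^{t,\Theta}$ satisfies*
$$\sup_{s\le t}\|\Lambda^q\Phi\|\lesssim\ell^qR^{-n/2},\qquad\int_0^t\|\Lambda^q\nabla_A\Phi\|^2ds\lesssim\ell^{2q+2}\mathcal B .$$

**Proof.** For functions of the first type, the Fourier coefficients in $x$ decay rapidly in $R\xi$. For the second type, they vanish when $R|\xi|\ge2\ell$, and contain only frequencies below $2\ell$ in $A$. Their $L^2(\mathcal M)$ norm is at most $C\ell^{-n}$, by the Sobolev embedding on $\mathcal M$. Summing over $\xi$, and using $n\geq2$, we find in both cases
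$$\|\Lambda^q\Theta\|\lesssim\ell^qR^{-n/2},\qquad\|\Theta\|^2_{H_x^{-1}H^1_A}\lesssim\ell^2R^{2-n}|\log\varepsilon| .$$
Then (5.2) gives the first bound, and also the second one in setting (F).

In setting (H), (5.3) and (5.2) give, for every $q'$,
$$\int_0^t\|\nabla_A\Phi\|^2ds\lesssim\ell^2\varepsilon|\log\varepsilon|R^{-n},\qquad\int_0^t\|\Lambda^{q'}\nabla_A\Phi\|^2ds\lesssim\ell^{2q'+2}R^{-n}.$$
We conclude by interpolation, with $q'>q/a$. ∎

**Lemma 6.2.** *Let $\mu$ be a probability measure and $w=\mu-F(t)$. Suppose that $[w]\le\sigma$, with $\varepsilon^{2n+3}\le\sigma\le R^{n/2}$. Then, for every smooth $f$,*
$$|w(f)|\lesssim\sigma\|\Lambda^mf\|,\qquad\mu(|f|^2)\lesssim\|\Lambda^{\bar n}f\|^2 .$$

**Proof.** For $\ell\le\varepsilon^{-a}$, the definition of $[w]$ gives $\|\mathsf P_\ell w\|\le\sigma\ell^{m-1}$. For larger $\ell$, we use that $w$ has bounded total variation. By the choice of $m$,
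$$\|\mathsf P_\ell w\|\lesssim\sup_y\|\mathsf P_\ell\delta_y\|\lesssim\ell^{\bar n}R^{-n/2}\le\sigma\ell^{m-1}.$$
Summing $\|\mathsf P_\ell w\|\,\|\mathsf P_\ell f\|$ over dyadic $\ell$ gives the first estimate.

Partition $\mathbb T^n$ into cubes $I$ of side comparable to $R$. Applying the first estimate to a smooth cutoff of $I$ gives $\mu(I\times\mathcal M)\lesssim R^n+\sigma R^{n/2}\lesssim R^n$. The rescaled Sobolev inequality gives
$$\sum_I\sup_{I\times\mathcal M}|f|^2\lesssim R^{-n}\|\Lambda^{\bar n}f\|^2 . \tag{6.1}$$
The second estimate follows. ∎

### 6.2 Concentration of the empirical measure

Let $w_t=\mu_t-F(t)$. The linear evolution of $w_0$ is defined by $w_t^{\rm lin}(\Theta)=w_0(\Phi^{t,\Theta}(0))$.

We shall replace suprema by finite maxima. By (5.2) and (6.1),
$$|w_t^{\rm lin}(f)|\lesssim R^{-n/2}\|\Lambda^{\bar n}f\|,\qquad\text{and}\qquad\partial_tw_t^{\rm lin}(f)=w_t^{\rm lin}(\mathcal L_tf).$$
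Every fixed derivative of $\Theta\in\mathcal F$, in its variables and in its parameter $x_0$ or $y$, is bounded by a power of $1/\varepsilon$. Hence $w_t^{\rm lin}(\Theta)$ is $\varepsilon^{-C}$-Lipschitz in $t$ and in the parameter, and $w_t(\Theta)$ is $\varepsilon^{-C}$-Lipschitz in the parameter.

By *the grid* we mean a net of pairs $(t,\Theta)\in[0,T_*]\times\mathcal F$, whose times include $0$ and whose mesh is a large enough fixed power of $\varepsilon$. It has at most $\varepsilon^{-C}$ points.

**Lemma 6.3.** *If the particles are initially independent with density $F(0)$, and $\varepsilon^{2n+3}\le\sigma\le1$, then*
$$\mathbb P\Big(\sup_{t\le T_*}[w_t^{\rm lin}]>\sigma/2\Big)\le\varepsilon^{-C}e^{-cNR^n\sigma^2}.$$

**Proof.** The variable $w_t^{\rm lin}(\Theta)$ is an average of $N$ independent centered variables. By Lemma 6.1 and (6.1), each has variance at most $CR^{-n}$ and is bounded by $C\ell^{\bar n}R^{-n}$. Bernstein's inequality gives
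$$\mathbb P\big(|w_t^{\rm lin}(\Theta)|>\sigma\ell^{\bar n}/4\big)\le2e^{-cNR^n\sigma^2}.$$
As $\bar n\le m-1-\bar n$, a union bound over the grid concludes. ∎

**Proposition 6.4.** *Let $\varepsilon^{2n+3}\le\sigma'\le\sigma/4$ and $\sigma\le R^{n/2}$, and assume*
$$\varepsilon^{-1}(T_*\mathcal B)^{1/2}\sigma^2\le\varepsilon^{a(\bar n+3)}\sigma' . \tag{6.2}$$
*Consider a deterministic initial configuration with $\sup_{t\le T_*}[w_t^{\rm lin}]\le\sigma/2$. Outside an event of probability at most*
$$\varepsilon^{-C}\exp(-cN\varepsilon\sigma'^2/\mathcal B),$$
*System (2.2) is defined on $[0,T_*]$, and for all $t\le T_*$ we have $[w_t-w_t^{\rm lin}]\le\sigma'$ and $[w_t]<\sigma$.*

**Proof.** Let $t_*$ be the first time at which $[w_t]\ge\sigma$, or $T_*$ if there is none. Put $j=KJ_w$. Up to time $t_*$, the test functions of the first type give
$$|(R\partial_x)^\alpha j|\lesssim\sigma,\qquad|\alpha|\le m. \tag{6.3}$$
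Thus $KJ_\mu=\bar J+j$ stays in a compact subset of $\mathcal U$, and (2.2) is defined on $[0,t_*]$.

Let $(t,\Theta)$ belong to the grid and let $\Phi=\Phi^{t,\Theta}$, which is deterministic. On $\{t\le t_*\}$, Itô's formula and (5.1) give
$$(w_t-w_t^{\rm lin})(\Theta)=\mathfrak m_t+\int_0^t\Big(\mathfrak q_s-\iint\mathcal N(F)\Phi\,dx\,dA\Big)ds .$$
Here $\mathfrak m$ is a continuous martingale, which we stop at $t_*$, with quadratic variation
$$\frac2{N\varepsilon}\int_0^{t\wedge t_*}\mu_s(|\nabla_A\Phi|^2)\,ds .$$
With $\Gamma^\sharp=\mathcal P(\bar J+j)-\mathcal P(\bar J)$, the nonlinear term is
$$\mathfrak q=\frac\kappa\varepsilon\,w(\Gamma^\sharp\cdot\nabla_A\Phi)+\frac\kappa\varepsilon\iint F\,\big(\Gamma^\sharp-d\mathcal P(\bar J)j\big)\cdot\nabla_A\Phi\,dx\,dA.$$

*The nonlinear term.* The function $\Gamma^\sharp$ also satisfies (6.3), and $|\Gamma^\sharp-d\mathcal P(\bar J)j|\lesssim\sigma^2$. Lemma 6.2 gives $|\mathfrak q|\lesssim\varepsilon^{-1}\sigma^2\|\Lambda^m\nabla_A\Phi\|$. By Lemma 6.1, (6.2) and $\ell\le\varepsilon^{-a}$,
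$$\ell^{\bar n+1-m}\int_0^t|\mathfrak q|\,ds\lesssim\ell^{\bar n+2}\varepsilon^{-1}(T_*\mathcal B)^{1/2}\sigma^2\le\varepsilon^a\sigma' .$$

*The residual.* It vanishes in setting (F). In setting (H), it contributes at most $C\varepsilon^{3n+4}R^{-n/2}\lesssim\varepsilon\sigma'$.

*The martingale.* By Lemmas 6.1 and 6.2, its quadratic variation is at most $C\ell^{2\bar n+2}\mathcal B/(N\varepsilon)$. Since $m-1-\bar n\ge\bar n+1$, the exponential martingale inequality gives
$$\mathbb P\big(\ell^{\bar n+1-m}|\mathfrak m_t|>\sigma'/4\big)\le2\exp(-cN\varepsilon\sigma'^2/\mathcal B).$$

*Between grid times.* For fixed $\Theta\in\mathcal F$, the stopped process $w_t(\Theta)$ has drift bounded by $\varepsilon^{-C}$. Its quadratic variation grows at rate at most $\varepsilon^{-C}/N$. If the mesh is small enough, its oscillation over one time step exceeds $\sigma'/4$ with probability at most $2e^{-N\sigma'^2}$. This is within the claimed bound, because $\mathcal B\ge\varepsilon$.

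Take a union bound over the grid. For $t\le t_*$, compare with the last grid time before $t$. Outside the exceptional event, we obtain $[w_t-w_t^{\rm lin}]\le\sigma'$ on $[0,t_*]$. Then $[w_{t_*}]\le3\sigma/4$, and continuity forces $t_*=T_*$. ∎

### 6.3 Proof of Theorem 3.1

In setting (H), take
$$\sigma=\varepsilon^{1/2+\delta/4}R^{n/2},\qquad\sigma'=\sigma/4 .$$
Condition (6.2) reads $4\sqrt T\,\varepsilon^{\delta/4-a}\le\varepsilon^{a(\bar n+3)}$. It holds for small $\varepsilon$, since $a(\bar n+4)<\delta/4$. By (3.2),
$$NR^n\sigma^2\ge N\varepsilon\sigma^2/\mathcal B=N\varepsilon^{1+\delta/2+2a}R^{2n}\ge\varepsilon^{-\delta/3}.$$

Apply Lemma 6.3, and then Proposition 6.4 conditionally on the initial configuration. With probability at least $1-\exp(-\varepsilon^{-\delta/4})$, the system is defined on $[0,T]$ and $[\mu_t-F(t)]\le\sigma\lesssim\varepsilon$ for all $t\le T$.

The test functions of the first type bound $K\rho_w$ and $KJ_w$ in $L^\infty$ by $C\sigma$. Lemma 6.2 gives the same bound for $w$ in $H^{-m}$. Finally, by Proposition 4.1, $F$ differs by $O(\eta)$ from the local equilibrium $\rho M_\Gamma$ of the theorem, and $K-1=O(R^2)=O(\eta)$ on smooth functions. ∎

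## 7 Persistence of flocks

We work in setting (F), with
$$\sigma'=\varepsilon^{9/4}R^{3n/2},\qquad\sigma=\varepsilon^{-a(\bar n+2)}R^{-n/2}\sigma'\le\varepsilon^2R^n .$$
These numbers satisfy the assumptions of Proposition 6.4. Indeed, (6.2) reads $\varepsilon^{1/4-a(2\bar n+5)}\le\varepsilon^{a(\bar n+3)}$, and $a(3\bar n+8)\le1/4$. Moreover,
$$NR^n\sigma'^2\ge N\varepsilon\sigma'^2/\mathcal B=N\varepsilon^{13/2+a}R^{4n}\ge\varepsilon^{-1/4}N_* . \tag{7.1}$$

Call a configuration *ordered* if $[\mu-M_\Gamma]\le2\sigma'$ for some $\Gamma\in\mathcal M$.

**Lemma 7.1.** *Start from an ordered configuration, with reference attitude $\Gamma$. With probability at least $1-e^{-4N_*}$, the system is defined on $[0,T_*]$, satisfies $[\mu_t-M_\Gamma]\le\sigma$ there, and is ordered at time $T_*$.*

**Proof.** Take $F=M_\Gamma$. By Lemmas 6.1 and 6.2, $|w_t^{\rm lin}(\Theta)|\lesssim\sigma'\ell^mR^{-n/2}$ for $\Theta\in\mathcal F$. Hence
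$$[w_t^{\rm lin}]\le C\varepsilon^{-a(\bar n+1)}R^{-n/2}\sigma'\le\sigma/2 .$$
So Proposition 6.4 applies. By (7.1) and $N_*\geq1$, its exceptional event has probability at most $e^{-4N_*}$. It remains to examine $w_{T_*}^{\rm lin}$.

Let $\Theta\in\mathcal F$ and $\Phi=\Phi^{T_*,\Theta}$. Interpolating (5.4) with (5.2), and using (6.1), we obtain
$$\|\Phi(0)-\Phi_\infty\|_{L^\infty}\le\varepsilon^{-C}\exp(-c\varepsilon^{-a})\le\sigma'^2 .$$

Since $w_0$ has zero mass, $w_0(\Phi_\infty)$ is a linear function of $\Pi\theta\in\mathfrak a$. By Lemma 6.2, this linear function has norm at most $C\sigma'$. So there is $X\in T_\Gamma\mathcal M$, independent of $\Theta$, with $|X|\lesssim\sigma'$ and
$$w_0(\Phi_\infty)=\iint\kappa(X\cdot A)M_\Gamma\,\Theta\,dx\,dA .$$

Put $\Gamma'=\mathcal P(\Gamma+X)$. Then $M_{\Gamma'}=M_\Gamma+\kappa(X\cdot A)M_\Gamma+O(\sigma'^2)$, and therefore
$$[\mu_{T_*}-M_{\Gamma'}]\le[w_{T_*}-w_{T_*}^{\rm lin}]+C\sigma'^2\le2\sigma' . \qquad ∎$$

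**Proof of Theorem 3.2.** By Lemma 6.3 and (7.1), the initial configuration is ordered with probability at least $1-e^{-4N_*}$. Using the Markov property, apply Lemma 7.1 on successive intervals of length $T_*\ge1$. At most $e^{N_*}+1$ intervals are needed, so the total probability of failure is at most
$$(e^{N_*}+2)e^{-4N_*}\le e^{-N_*}.$$

On the complementary event, each $t\le e^{N_*}$ has some $\Gamma_t$ with $[\mu_t-M_{\Gamma_t}]\le\sigma\le\varepsilon^2$. The test functions of the first type give the stated $L^\infty$ bound. Integrating it in $x$ gives $|\frac1N\sum_iA_i-c_1\Gamma_t|\le\varepsilon$, which implies the assertion on the order parameter. ∎

## 8 Conclusion

We have derived self-organized hydrodynamics from noisy particles with local alignment, with a number of particles polynomial in the scale separation. The viscous limit holds on all the homogeneous spaces of Section 2.1. The inviscid limit and the persistence of flocks hold under (S), hence for rigid bodies and for the Vicsek model in every dimension. Besides determining the fluid equations, the GCI provide the decomposition in which the linearized dynamics is dissipative.

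Several questions are not settled here. We have not treated $R<\lambda_0\varepsilon$, where the smoothing due to the sensing kernel no longer dominates the transport error in (5.11). Theorem 3.1 stops when the fluid solution loses regularity. Finally, both theorems require the number of neighbors $NR^n$ to grow like a power of $1/\varepsilon$. Theorem 3.2 is thus a metastability result, and it does not establish an ordered phase in infinite volume at fixed density.
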